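# Steering a solidification front from the boundary: exact controllability of the Stefan problem with surface tension and uniform control of the phase field system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how far a solidification front can be governed by the temperature at the wall of the container. For the two-phase Stefan problem with surface tension and kinetic undercooling, in any dimension $n\ge2$, we prove global exact controllability to trajectories in arbitrarily short time. If every component of each phase touches the controlled part of the wall, one smooth solution can be steered exactly onto another if and only if their phase configurations are isotopic. No smallness or symmetry is required. Under a weaker hypothesis, which covers a crystal surrounded by its melt, the front can be made to follow any smooth motion with arbitrary accuracy. The same controls work for phase field systems of Caginalp type with a regular or double obstacle potential and a dynamic boundary condition. Consequently, any phase pattern can be approximated at a cost independent of the interface thickness.

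## 1. Introduction

The subject of this paper is the control of a phase boundary by heating and cooling the wall of a container $\Omega$. Our starting point is the work of Colli, Gilardi and Marinoschi [8] on the boundary control of a phase field system. With the interface thickness $\varepsilon$ made explicit, we consider their system in the form

$$\partial_t\theta-\Delta\theta+\lambda(\varphi)\partial_t\varphi=0\quad\text{in }(0,T)\times\Omega, \tag{1.1}$$

$$\varepsilon\partial_t\varphi-\sigma\varepsilon\Delta\varphi+\sigma\varepsilon^{-1}W'(\varphi)+\partial I_{[0,1]}(\varphi)\ni\theta\lambda(\varphi)\quad\text{in }(0,T)\times\Omega, \tag{1.2}$$

$$\partial_{\mathbf n}\theta+\tau\partial_t\theta+\alpha(\theta-mu)=0\quad\text{on }(0,T)\times\Gamma, \tag{1.3}$$

with $\partial_{\mathbf n}\varphi=0$ on $\Gamma:=\partial\Omega$. Here $\theta$ is the temperature, $\varphi$ the order parameter, $u$ the control, and $m$ the characteristic function of a portion $\Gamma_0$ of the wall. Typical choices of $W$ are multiples of $r^2(1-r)^2$, the regular potential, and of $r(1-r)$, which gives the double obstacle potential. The unknown $\sqrt\varepsilon\,\varphi$ restores the normalization of [8].

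In [8], optimal controls are shown to exist for a cost containing the distance of $\varphi(T)$ from a target, and necessary conditions are derived. The purpose of such problems, stated explicitly in [9], is to put the interface at a prescribed place. Optimality conditions do not say which places can be reached, or whether the required controls stay bounded as the interface becomes thin. These are controllability questions for the limit problem as $\varepsilon\to0$, namely

$$\partial_t(\theta+\ell\chi)-\Delta\theta=0\ \text{ in }\Omega,\qquad V=-\sigma H+\ell\theta\ \text{ on }S(t). \tag{1.4}$$

Here $\chi$ is the characteristic function of the liquid, and the interface $S(t)$ has normal velocity $V$ and mean curvature $H$.

We prove that, when all parts of both phases touch $\Gamma_0$, topology is the only obstruction to steering (1.4) exactly from one smooth solution to another in any given time. We also prove that a crystal away from the wall can be given any shape approximately, and we transfer both results to (1.1)–(1.3).

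We briefly review earlier work. Controllability of phase field systems with fixed $\varepsilon$ is studied in [1, 3, 17] for interior controls and in [18] for a boundary control in one dimension. These results are local or require nonlinearities of nearly linear growth. For the Stefan problem, local results that include the position of the front are known in one dimension [2, 4]. The two-dimensional result of [10] is local and concerns the temperature. The closest work is that of Geshkovski and Maity [15]. They prove null controllability of a *linearized* problem with the Gibbs–Thomson law, without kinetic term, in a periodic strip. We know of no earlier exact controllability result, even a local one, for the front and the temperature in a nonlinear multidimensional Stefan problem with surface tension. Local well-posedness of (1.4) is due to Chen and Reitich [6], and the sharp interface limit was studied by Soner [24] and by Caginalp and Chen [5].

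Several ideas come from elsewhere. Moving a surface by Runge approximation follows the work of Glass and Horsin on perfect fluids [16]. The Carleman weights are those of Fursikov and Imanuvilov [14]. Absorbing terms by regularity estimates where the weight is smallest is a device from the control of fluids; see [19]. The time iteration descends from Lebeau and Robbiano [21]; see also [22]. The relative energy is that of Fischer, Laux and Simon [13], and the need to correct for a kink in the reference solution was met by Fischer and Hensel [12].

Three steps are specific to our problem. We confine the front to a thin tube outside which the temperature may be enormous. We recover the adjoint interface variable from the adjoint temperature with a sufficiently small loss. Finally, we estimate the heat potential of a displaced front without loss.

The results are stated in Section 2, and Section 3 sets up the state system. The interface is steered in Section 4, and exact controllability is proved in Section 5. Section 6 returns to the phase field system. The Appendix contains the Carleman estimate.

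## 2. Statement of the problem and results

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded, connected and smooth. Its boundary may be disconnected. Let $\Gamma_0\subset\Gamma$ be nonempty and relatively open, and let $\sigma,\ell,\alpha,T>0$ and $\tau\ge0$.

A *configuration* is a nonempty smooth closed hypersurface $S\subset\Omega$, together with a locally constant function $\chi:\Omega\setminus S\to\{0,1\}$ that jumps across $S$. The components of $\Omega\setminus S$ are its *regions*. A region is *accessible* if its boundary meets $\Gamma_0$.

A *motion* is the family of images of a configuration under a smooth family of diffeomorphisms of $\overline\Omega$, starting at the identity and equal to it near $\Gamma$. Configurations joined by a motion are *isotopic*. Motions preserve accessibility. We denote by $d$ the signed distance from $S(t)$, positive where $\chi=1$. On $S(t)$ we set $\nu=\nabla d$, $V=\partial_td$ and $H=-\Delta d$.

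A *trajectory* on a compact time interval consists of a motion and a continuous function $\theta$, smooth up to the boundary on either side of the interface, that satisfy (1.4) and (1.3) for some smooth $u$. The first equation in (1.4) means that $\theta$ solves the heat equation in each region and that $\partial_\nu\theta|_{\chi=1}-\partial_\nu\theta|_{\chi=0}=\ell V$ on $S(t)$.

The initial state is given by a trajectory $(\theta^0,\chi^0)$ defined on some interval $[0,t^0]$, however short. Remark 3.3 explains why this is no real restriction.

**Theorem 2.1 (global exact controllability).** *Assume that $\tau=0$ or $\Gamma_0=\Gamma$, and that every region of $\chi^0(0)$ is accessible. Let $(\bar\theta,\bar\chi)$ be any trajectory on $[0,T]$. There exists a trajectory on $[0,T]$ that coincides with $(\theta^0,\chi^0)$ near $t=0$ and with $(\bar\theta,\bar\chi)$ near $t=T$ if and only if $\chi^0(0)$ and $\bar\chi(0)$ are isotopic.*

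The model case is a solid of arbitrary shape grown around a cooled core, with the melt filling the rest of the container. If $\tau=0$, an arbitrarily small patch on the core and another on the outer wall suffice.

**Theorem 2.2 (tracking).** *Let $\tau\ge0$ and $\Gamma_0$ be arbitrary. Assume that each component of the initial interface borders at least one accessible region. Let $M(t)$, $0\le t\le T$, be the interfaces of any motion starting at $\chi^0(0)$, and let $\delta>0$. Then there is a trajectory, equal to $(\theta^0,\chi^0)$ near $t=0$, whose interface at each $t\in[0,T]$ is a normal graph over $M(t)$ with $C^1$ norm less than $\delta$.*

This applies, for instance, to finitely many crystals floating in a connected melt.

For the phase field system we assume that $W\in C^2([0,1])$ is positive in $(0,1)$ and vanishes at $0$ and $1$, that $\lambda$ is Lipschitz continuous, and that

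$$\int_0^1\sqrt{2W}=1,\qquad \int_0^1\lambda=\ell,\qquad|\lambda|\le C\sqrt W. \tag{2.1}$$

Solutions are understood in the energy class: $\theta_\varepsilon\in H^1(0,T;L^2)\cap L^\infty(0,T;H^1)$, $\tau\partial_t\theta_\varepsilon|_\Gamma\in L^2$, and $\varphi_\varepsilon\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$. For $n=3$, $\tau>0$ and regular data, existence and uniqueness are proved in [8]. The data are *well prepared* for a trajectory $(\theta,\chi)$ if $\theta_\varepsilon(0)=\theta(0)$, $\varphi_\varepsilon(0)\to\chi(0)$ in $L^1(\Omega)$, and

$$\int_\Omega\Big(\frac\varepsilon2|\nabla\varphi_\varepsilon(0)|^2+\frac1\varepsilon W(\varphi_\varepsilon(0))\Big)\to\mathcal H^{n-1}(S(0)).$$

**Theorem 2.3.** *Let $(\theta,\chi)$ be a trajectory on $[0,T]$ with control $u$. Let $(\theta_\varepsilon,\varphi_\varepsilon)$ solve (1.1)–(1.3) with the same control and well prepared data. Then $(\theta_\varepsilon,\varphi_\varepsilon)\to(\theta,\chi)$ in $C([0,T];L^2(\Omega)^2)$ as $\varepsilon\to0$.*

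**Corollary 2.4.** *Let the data be well prepared for $(\theta^0,\chi^0)$.*

*(i) Under the assumptions of Theorem 2.1, with isotopic configurations, there is a smooth control independent of $\varepsilon$ such that $(\theta_\varepsilon,\varphi_\varepsilon)(T)\to(\bar\theta,\bar\chi)(T)$ in $L^2(\Omega)^2$.*

*(ii) Under the assumptions of Theorem 2.2, for every measurable $A\subset\Omega$ and every $\delta>0$ there is a smooth control independent of $\varepsilon$ such that*
$$\limsup_{\varepsilon\to0}\int_\Omega|\varphi_\varepsilon(T)-\mathbf 1_A|^2\le\delta.$$

Thus the terminal cost of [8] can be made arbitrarily small, for any target $\mathbf 1_A$, within a control box that does not depend on $\varepsilon$. We do not treat interfaces meeting the wall or the law without kinetic term. Also, (2.1) requires the latent heat function to vanish in the pure phases.

Below, $C$ and $c$ denote positive constants that may change from line to line. They may depend on the reference motion and temperature, but not on the parameters $\varrho$, $N$ and $\varepsilon$.

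## 3. The state system

Until the end of Section 5 we assume that $\tau=0$ or $\Gamma_0=\Gamma$, except in the last step of Section 4.

**Enlarging the container.** On each component of $\Gamma$ that meets $\Gamma_0$, push a small piece of $\Gamma_0$ outwards. This gives a smooth domain $O\supset\Omega$ that coincides with $\Omega$ near $\Gamma\setminus\Gamma_0$. Let $\omega\Subset O\setminus\overline\Omega$ consist of one ball in each bulge. Regions extend to $O$, and the accessible ones are those meeting $\omega$. Consider

$$\begin{gathered}\partial_t(\theta+\ell\chi)-\Delta\theta=F\ \text{ in }O,\qquad \partial_{\mathbf n}\theta+\alpha\theta=g\ \text{ on }\partial O,\\ V=-\sigma H+\ell(\theta+k)\ \text{ on }S(t).\end{gathered} \tag{3.1}$$

We call smooth data *admissible* if $k=0$, $F=0$ in $\Omega$ and $g=0$ on $\Gamma\setminus\Gamma_0$. A piecewise smooth solution with admissible data restricts to a trajectory, whose control is read off from (1.3). Conversely, any smooth extension of a trajectory to $\overline O$ solves (3.1) with admissible data. We fix such extensions of $\theta^0$ and $\bar\theta$.

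**Reduction to a reference motion.** Let $(S_*,\chi_*)$ be a motion, with signed distance $d$, nearest point projection $\Pi$ and space-time interface $\mathcal S$. Fix $\delta_0\in(0,1/5)$ such that $d$ is smooth in the tube $\{|d|\le5\delta_0\}\subset\Omega$. Fix a smooth cutoff $0\le\zeta\le1$, equal to $1$ on $[-\delta_0,\delta_0]$ and supported in $[-2\delta_0,2\delta_0]$. Functions on $\mathcal S$ are extended as constants along normals, and $\dot h$ is the normal time derivative.

For small $h$, the Hanzawa map $X_h=x+\zeta(d)h\nabla d$ (see [23]) carries $S_*(t)$ onto the normal graph of $h$. Set
$$\Theta=\theta\circ X_h,\quad J=\det DX_h,\quad \mathsf A=J\,DX_h^{-1}DX_h^{-T},\quad b=J\,DX_h^{-1}\partial_tX_h.$$
Since $\partial_tJ=\operatorname{div}b$, problem (3.1) becomes

$$\partial_t(J\Theta)-\operatorname{div}(\mathsf A\nabla\Theta+\Theta b)+\ell(JV_*-b\cdot\nu)\delta_{S_*}-J\,F\circ X_h=0, \tag{3.2}$$

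$$\ell(\Theta+k\circ X_h)-V[h]-\sigma H[h]=0\quad\text{on }\mathcal S. \tag{3.3}$$

Equation (3.2) is understood weakly and includes the Robin condition. The Jacobian $J=(1+\zeta'h)\det(I+\zeta h\nabla^2d)$ contains no derivative of $h$. The matrix $\mathsf A$ is a smooth function of $(t,x,h,\nabla h)$. The quantities $b$, $V[h]$, $H[h]$ are affine in $(\dot h,\nabla^2h)$, with coefficients of the same kind.

For $2\le r<\infty$ put
$$\mathbb F_1^r=L^r\big(W^{1,r'}(O)^*\big),\qquad\mathbb E_1^r=\{\vartheta\in L^r(W^{1,r}(O)):\partial_t\vartheta\in\mathbb F^r_1\},$$
$$\mathbb F_2^r=L^r(\mathcal S),\qquad\mathbb E_2^r=W^{2,1}_r(\mathcal S),$$
and let $\mathbb E^r$, $\mathbb F^r$ be the products. The time traces of $\mathbb E^r$ form the space $\mathbb X^r=W^{1-2/r,r}(O)\times W^{2-2/r,r}(S_*(t))$. No compatibility condition arises at this regularity.

We omit the superscript when $r=n+3$. In that case $\Theta$, $h$ and $\nabla h$ are Hölder continuous for $(\Theta,h)\in\mathbb E$. Moreover, $J$ is a multiplier of $\mathbb E_1$, because $J$ and $\nabla J$ are continuous and $\partial_tJ\in L^r$. Hence, for smooth data, the left-hand sides of (3.2)–(3.3) define a smooth map $\mathcal N$ from $\{(\Theta,h)\in\mathbb E:\|h\|_\infty\text{ small}\}$ to $\mathbb F$. It is jointly $C^1$ when $F$ and $k$ vary in $C^1([0,T]\times\overline O)$.

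Let $\theta_*$ be Lipschitz continuous in $(t,x)$, and take $k=0$. The derivative of $\mathcal N$ at $(\theta_*,0)$ is

$$\mathcal L(\vartheta,\eta)=\big(P\vartheta-\mathfrak m\dot\eta+M_0\eta,\ \ Q\eta+\ell\vartheta|_{\mathcal S}\big), \tag{3.4}$$

where $P=\partial_t-\Delta$ with the Robin condition, and
$$\mathfrak m=\zeta(d)\nabla d\cdot\nabla\theta_*+\ell\delta_{S_*},\qquad Q\eta=\dot\eta-\sigma\Delta_{S_*}\eta-\sigma|\nabla^2d|^2\eta.$$
The operator $M_0$ acts at each time separately and is uniformly bounded from $W^{1,r}(S_*(t))$ to $W^{1,r'}(O)^*$. For a function $\beta$ of time alone, we thus have

$$\mathcal L(\beta\vartheta,\beta\eta)=\beta\mathcal L(\vartheta,\eta)+\beta'(\vartheta-\mathfrak m\eta,\eta). \tag{3.5}$$

**Lemma 3.1.** *On every interval $(t_0,t_1)\subset(0,T)$, the map $U\mapsto(\mathcal LU,U(t_0))$ is an isomorphism from $\mathbb E^r$ onto $\mathbb F^r\times\mathbb X^r$. The bounds are uniform for $t_1=T$ and $t_0\le3T/4$.*

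*Proof.* The operators $P$ and $Q$, each paired with the initial trace, are isomorphisms between the corresponding factors. This is maximal $L^r$ regularity for the heat equation in divergence form and on a closed manifold [11, 23]. The term $-\mathfrak m\dot\eta+M_0\eta$ is bounded from $\mathbb E^r_2$ to $\mathbb F^r_1$. So the triangular system obtained by dropping $\ell\vartheta|_{\mathcal S}$ is invertible.

If $\vartheta(t_0)=0$, then $\|\vartheta\|_{\mathbb F_1^r}\le(t_1-t_0)\|\partial_t\vartheta\|_{\mathbb F_1^r}$. The trace map $W^{1,r}(O)\to L^r(S_*(t))$ is compact, so Ehrling's inequality shows that the dropped term has small norm on short intervals. A Neumann series and finitely many time steps complete the proof. $\square$

**Lemma 3.2.** *A solution $(\Theta,h)\in\mathbb E$ of (3.2)–(3.3) with smooth data gives a piecewise smooth solution of (3.1) at all times after the initial one.*

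*Proof.* We use parabolic Hölder spaces. The coefficients and the source in (3.3) are $C^a$ for some $a\in(0,1)$, so $h\in C^{2+a}$ after the initial time.

Suppose $h\in C^{j+a}$ with $j\ge2$. Then $\mathsf A\in C^{j-1+a}$, while $b$ and the surface density in (3.2) are in $C^{j-2+a}$. The Schauder estimates for transmission problems give $\Theta\in C^{j-1+a}$ on each side of $\mathcal S$. For $j=2$ one uses their divergence form version [7], and for $j\ge3$ the classical one [20]. Now (3.3) gives $h\in C^{j+1+a}$, and we iterate. Near $\partial O$ the equation is the heat equation with smooth data. $\square$

**Remark 3.3.** Any configuration and any Lipschitz temperature $\theta_0$ generate a local solution. Take the constant motion, $\theta_*=\theta_0$ and zero data. For small $t^0$, the inverse function theorem solves $\mathcal N(U)=\mathbf 1_{t>t^0}\,\mathcal N(\theta_0,0)$ with $U(0)=(\theta_0,0)$. By Lemma 3.2, this is a trajectory on $[t',t^0]$ for every $t'>0$. Thus Theorems 2.1 and 2.2 apply to such states after an arbitrarily short initial delay.

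## 4. Steering the interface

We first realize a prescribed motion exactly, at the price of a heat source in the accessible regions. We then move that source into $\omega$.

**Lemma 4.1.** *Assume the hypothesis of Theorem 2.2, and let $\chi_*$ be a motion on $[0,T]$ equal to $\chi^0$ near $t=0$. There is a continuous, piecewise smooth $\theta_*$ such that $(\theta_*,\chi_*)$ solves (3.1) with $k=0$ and $F=f+R$, where:*

- *$(f,g)$ is admissible;*
- *$R$ is smooth, vanishes to infinite order on $\mathcal S$, and vanishes in the inaccessible regions;*
- *$\theta_*=\theta^0$ and $R=0$ on some interval $[0,t_a]$, $t_a>0$.*

*If all regions are accessible and $\chi_*=\bar\chi$ on $[T/4,T]$, we can also require $\theta_*=\bar\theta$ and $R=0$ on $[T/3,T]$.*

*Proof.* The interface law prescribes the value $\theta_*=(V_*+\sigma H_*)/\ell$ on $\mathcal S$. In each inaccessible region, solve the heat equation with this Dirichlet datum, the homogeneous condition on the wall, and initial value $\theta^0(0)$. The solution equals $\theta^0$ for small times, and so it is smooth up to the boundary.

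In the accessible regions, start from $\theta^1=\beta_0(t)\theta^0+\beta_1(t)\bar\theta$. The cutoff $\beta_0$ equals $1$ on some $[0,t_a]$ and is supported in an initial subinterval of $[0,T/4)$ on which $\chi_*=\chi^0$. For the first assertion take $\beta_1=0$. For the last one, take $\beta_1$ supported in $(T/4,T]$ and equal to $1$ on $[T/3,T]$.

Next we choose the normal derivatives on each component of $\mathcal S$. If one side is inaccessible, the jump condition determines the derivative on the other side, which is accessible. If both sides are accessible, keep the derivative of $\theta^1$ on one side and let the jump condition determine the other.

On each accessible side we now have smooth Cauchy data. The heat equation determines all higher normal derivatives recursively. By Borel's lemma, we can add to $\theta^1$ a function supported near $\mathcal S$ so that the sum $\theta_*$ has this Taylor series. All coefficients of the correction vanish on $[0,t_a]$, and also on $[T/3,T]$ in the last case. Hence so does the correction.

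Finally, set $f=\beta_0(\partial_t-\Delta)\theta^0+\beta_1(\partial_t-\Delta)\bar\theta$ and $R=(\partial_t-\Delta)\theta_*-f$, computed in each region. $\square$

Put $t_b=T/3$ in the last case of the lemma, and $t_b=T$ otherwise.

**Proposition 4.2.** *For every small $\varrho>0$ there is $f_\varrho\in C_c^\infty((t_a,t_b)\times\omega)$ such that (3.1), with the admissible data $(f+f_\varrho,g)$, has a piecewise smooth solution on $[0,T]$. This solution equals $(\theta^0,\chi^0)$ on $[0,t_a]$ and satisfies $\|h\|_{\mathbb E_2}\le C\varrho^2$. If $t_b=T/3$, then also*

$$\|(\Theta-\bar\theta,h)(T/2)\|_{\mathbb X}\le C\varrho^2. \tag{4.1}$$

*Proof.* Let $\zeta_\varrho=\zeta(\delta_0d/\varrho)$ and $R_\varrho=(1-\zeta_\varrho)R$. Then $R_\varrho$ vanishes in the space-time tube $\mathcal T_\varrho=\{|d|\le\varrho\}$. Since $R$ is flat on $\mathcal S$, we have $\|R-R_\varrho\|_{C^1}\le C\varrho^2$.

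**Approximation.** Let $k[G]$ solve $Pk=G$ with $k(0)=0$, and set
$$\mathcal KG=\big(k[G]|_{\mathcal T_\varrho},\,k[G](t_b)\big)\in L^2(\mathcal T_\varrho)\times L^2(O).$$
We claim that $\mathcal KR_\varrho$ lies in the closure of $\mathcal K\big(C_c^\infty((t_a,t_b)\times\omega)\big)$.

Let $\Xi$ be orthogonal to this subspace, and put $p=\mathcal K^*\Xi$. For $t_a<t<t_b$, the function $p$ solves the backward heat equation outside $\mathcal T_\varrho$ and vanishes in $\omega$. It is analytic in $x$ outside the tube. An accessible region with a thin collar removed is connected and meets $\omega$, so $p$ vanishes there. Hence $(\Xi,\mathcal KR_\varrho)=\iint pR_\varrho=0$, which proves the claim.

Thus we can choose $f_\varrho$ so that $k:=k[f_\varrho-R_\varrho]$ is as small as we wish in $L^2(\mathcal T_\varrho)$ and at time $t_b$. In the tube, $k$ solves the homogeneous heat equation. By interior estimates, we may therefore require that $\tilde k:=\zeta_{\varrho/4}k$ satisfy $\|\tilde k\|_{C^1}\le\varrho^2$. If $t_b=T/3$, there is no source after $t_b$, and we may also require $\|k(T/2)\|_{C^1(\overline O)}\le\varrho^2$. No other bound on $k$ is needed.

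**Confinement.** Consider (3.1) with source $f+R_\varrho$, boundary datum $g$ and interface forcing $\tilde k$. These data differ from those of $(\theta_*,\chi_*)$ by $O(\varrho^2)$ in $C^1$. By Lemma 3.1 and the implicit function theorem, there is a solution $(\theta',\chi)$ with the same initial state and
$$\|(\Theta'-\theta_*,h)\|_{\mathbb E}\le C\varrho^2.$$
By local uniqueness it equals the reference on $[0,t_a]$. By Lemma 3.2 it is piecewise smooth.

For small $\varrho$ we have $|h|\le C\varrho^2<\varrho/4$, so $\tilde k=k$ on the interface. Therefore $(\theta'+k,\chi)$ solves (3.1) with source $f+f_\varrho$ and no interface forcing. Since $\Theta=\Theta'+k\circ X_h$, estimate (4.1) follows as well. $\square$

**Proof of Theorem 2.2.** For small $t$, both $M(t)$ and the interface of $\chi^0(t)$ are normal graphs over $M(0)$, with heights tending to zero in $C^\infty$. Interpolating the heights on a short initial interval gives a motion $\chi_*$ that equals $\chi^0$ near $t=0$ and is uniformly as close to $M$ in $C^1$ as we wish. Apply Lemma 4.1 and Proposition 4.2, and let $\varrho$ be small.

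**The case $\tau>0$, $\Gamma_0\ne\Gamma$.** In (3.1) use the boundary condition $\partial_{\mathbf n}\theta+\tau\partial_t\theta+\alpha\theta=g$. The linear heat equation with this condition is well posed in the energy class [8, Section 3]. Solutions that vanish near $t=0$ and have smooth data near the wall are smooth up to the wall, by differentiation in time and elliptic regularity. Two changes are needed.

In Lemma 4.1, use the dynamic condition in the inaccessible regions. In the accessible ones, add to $\theta^1$ a term $\beta_0'(t)v$. Here $v$ is supported near $\partial O$ and satisfies $v=0$ and $\partial_{\mathbf n}v=-\tau\theta^0$ on $\partial O$. This keeps $g=0$ on $\Gamma\setminus\Gamma_0$.

In the confinement step, the first equation for the deviation $(\vartheta,h)$ consists of $P\vartheta$ and terms supported in $\mathcal T_{2\delta_0}$. Replace $\mathbb F_1$ by its closed subspace of elements supported there. Replace $\mathbb E_1$ by the corresponding solutions of the heat equation with the homogeneous dynamic condition and zero initial value. Such a solution differs from the Robin solution by a solution of the homogeneous heat equation with zero initial value. All derivatives of this difference near the tube are bounded by the norm of the source. Hence the proof of Lemma 3.1 and the implicit function argument still apply. The approximation step is unchanged. $\square$

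## 5. The adjoint problem and exact controllability

In this section all regions are accessible, and $\mathcal L$ is the linearization at $(\bar\theta,\bar\chi)$. Fix open sets $\omega_0\Subset\omega_1\Subset\omega$ that meet every region. Fix $\beta\in C_c^\infty(0,1)$ with $0\le\beta\le1$ and $\beta=1$ on $[1/4,3/4]$. For a large integer $N$ and $t_0\in[T/2,3T/4]$, set
$$I=(t_0,t_0+N^{-1/4}),\qquad\rho(t)=\beta\big(N^{1/4}(t-t_0)\big)^N,\qquad L=N^{5/4}.$$
Distinguishing the cases $\beta\ge1/2$ and $\beta\le1/2$, we see that

$$|\rho^{(j)}|\le CL^j(\rho+2^{-N}),\qquad j=1,2. \tag{5.1}$$

The dual of $\mathbb F^2$ on $I$ is $L^2(I;H^1(O))\times L^2(\mathcal S)$. Let $\mathcal Z$ be its closed subspace of pairs $Z=(p,q)$ such that

$$\langle\mathcal LU,Z\rangle=0\quad\text{for every }U\in\mathbb E^2\text{ vanishing at both ends of }I. \tag{5.2}$$

This is the adjoint problem.

**Proposition 5.1.** *For all large $N$, uniformly in $t_0$, every $Z\in\mathcal Z$ satisfies*
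$$\|\rho Z\|\le2^N\|\rho p\|_{L^2(I\times\omega_1)}+2^{-N/3}\|Z\|.$$

*Proof.* Set $\varsigma=2^{-N}\|Z\|$ and
$$\mathsf x=\|\rho p\|_{L^2(I\times O)}+\varsigma,\qquad\mathsf y=\|\rho p\|_{L^2(I;H^1)}+\varsigma,\qquad\mathsf z=\|\rho q\|_{L^2(\mathcal S)}.$$
Taking $U=(\vartheta,0)$ in (5.2) gives

$$\langle P\vartheta,p\rangle+\ell\int_{\mathcal S}\vartheta q=0. \tag{5.3}$$

In other words, $-\partial_tp-\Delta p=-\ell q\,\delta_{S_*}$ with the Robin condition. In particular, $p$ is smooth away from $\mathcal S$.

**First estimate.** Test (5.3) with $\rho^2p$. Using (5.1) and the trace inequality $\|v\|_{L^2(S_*)}^2\le C\|v\|_{L^2}\|v\|_{H^1}$, we get

$$\mathsf y^2\le CL\mathsf x^2+C\mathsf z\,\mathsf x^{1/2}\mathsf y^{1/2}. \tag{5.4}$$

**Second estimate.** Let $\eta$ solve $(Q+L)\eta=\rho q$ with $\eta(t_0)=0$. Testing with $\eta$ and then using maximal regularity, we find
$$L\|\eta\|_{L^2}+\|\eta\|_{\mathbb E_2^2}\le C\mathsf z.$$
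Take $U=(0,\rho\eta)$ in (5.2). By (3.4) and (3.5),

$$\mathsf z^2=\int_{\mathcal S}(L\rho-\rho')\eta q+\langle\mathfrak m\dot\eta-M_0\eta,\rho p\rangle+\langle\mathfrak m\eta,\rho'p\rangle. \tag{5.5}$$

The middle term is at most $C\mathsf z\mathsf y$. The bulk part of the last term is at most $C\mathsf z\mathsf x$. It remains to estimate two integrals over $\mathcal S$.

Let $a(t)$ be either $L\rho$ or $\rho'$, and use in (5.3) the two test functions
$$\vartheta=a\,\zeta(d)\,\eta\qquad\text{and}\qquad\vartheta=a\,|d|\,\zeta(d)\,\eta.$$
For the first, $P\vartheta$ belongs to $L^2$. The second vanishes on $\mathcal S$, and $P\vartheta$ is the sum of an $L^2$ function and $-2a\eta\,\delta_{S_*}$. Hence, by (5.1),
$$\Big|\int_{\mathcal S}a\eta q\Big|+\Big|\int_{\mathcal S}a\eta p\Big|\le C\|ap\|_{L^2(I\times O)}\|\eta\|_{\mathbb E^2_2}+C\|a'p\|_{L^2(I\times O)}\|\eta\|_{L^2}\le CL\,\mathsf x\mathsf z.$$
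Thus (5.5) yields $\mathsf z\le C(L\mathsf x+\mathsf y)$. Inserting this in (5.4) and applying Young's inequality, we obtain

$$\mathsf y\le CL^{2/3}\mathsf x,\qquad\mathsf z\le CL\,\mathsf x. \tag{5.6}$$

The essential point is that $L^{2/3}=N^{5/6}$ is smaller than $N$ by a power of $N$.

**Third estimate.** Let $\gamma$ be the weight of Lemma 7.1, which is comparable to the distance from $S_*(t)\cup\partial O$. The trace inequality on parallel surfaces gives
$$\|\rho p\|^2_{L^2(\gamma<\kappa)}\le C\kappa\,\mathsf x\mathsf y.$$
Choose $\kappa=c_0N^{-5/6}$ with $c_0$ small. By (5.6) the right-hand side is at most $\mathsf x^2/4$, so that

$$\mathsf x\le2\varsigma+2\|\rho p\|_{L^2(\gamma\ge\kappa)}. \tag{5.7}$$

Let $\zeta^*$ be a fixed smooth function of $\gamma/\kappa$, equal to $0$ for $\gamma\le\kappa/4$ and to $1$ for $\gamma\ge\kappa/2$. We apply Lemma 7.1 to $w=\rho\zeta^*p$ with $s=c_1N$, where $c_1$ is chosen so that $e^{s\gamma}\le2^{N/2}$. We have
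$$(\partial_t+\Delta)w=\rho'\zeta^*p+\rho\,[\partial_t+\Delta,\zeta^*]\,p.$$
The first term is bounded by $CL|w|+CL2^{-N}|p|$. The contribution of $CL|w|$ is absorbed, since $L=o(s^{3/2})$. The second term is supported in $\{\gamma\le\kappa/2\}$ and has $L^2$ norm at most $C\kappa^{-2}\mathsf y\le CL^2\mathsf x$. The gradient on $\omega_0$ is estimated by Caccioppoli's inequality and (5.1). Altogether,
$$\|\rho p\|_{L^2(\gamma\ge\kappa)}\le CL^2e^{-s\kappa/2}\,\mathsf x+CL2^{N/2}\big(\varsigma+\|\rho p\|_{L^2(I\times\omega_1)}\big).$$
As $s\kappa=c_0c_1N^{1/6}$, the first term is absorbed in (5.7). By (5.6), we conclude that
$$\mathsf y+\mathsf z\le CL^22^{N/2}\big(2^{-N}\|Z\|+\|\rho p\|_{L^2(I\times\omega_1)}\big).$$
This proves the assertion for large $N$. $\square$

**Proposition 5.2.** *For large $N$ and every $U_0\in\mathbb X$ there is $f\in C_c^\infty(I\times\omega)$ with the following properties. For every $j$, $\|f\|_{C^j}\le C_j8^N\|U_0\|_{\mathbb X}$. The solution of $\mathcal LU=(f,0)$, $U(t_0)=U_0$, satisfies*
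$$\|U(t_0+2N^{-1/4})\|_{\mathbb X}\le2^{-N/4}\|U_0\|_{\mathbb X}.$$

*Proof.* Let $U^0$ be the solution with $f=0$. Let $\beta_2(t)$ be a cutoff equal to $1$ on the first quarter of $I$ and to $0$ from the last quarter on. By (3.5), $G=\mathcal L(\beta_2U^0)$ is supported where $\rho=1$, and $\|G\|_{\mathbb F^2}\le CN^{1/4}\|U_0\|_{\mathbb X}$.

Take $0\le\zeta_\omega\in C_c^\infty(\omega)$ equal to $1$ on $\omega_1$, and give $\mathcal Z$ the scalar product
$$4^N\iint\rho^2\zeta_\omega\,p\,\tilde p+4^{-N/3}(Z,\tilde Z).$$
By Proposition 5.1, the functional $\langle G,\cdot\rangle$ has norm at most $\sqrt2\|G\|$ for this product. Let $\hat Z=(\hat p,\hat q)$ represent it. Put $f=4^N\rho^2\zeta_\omega\hat p$ and $G'=4^{-N/3}(\hat Z,\cdot)\in\mathbb F^2$. Then
$$\|\hat Z\|\le C2^{N/3}\|G\|,\qquad\|G'\|\le C2^{-N/3}\|G\|.$$
The bounds on $f$ follow from interior estimates for $\hat p$, whose constants are powers of $N$.

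The element $G-(f,0)-G'$ annihilates $\mathcal Z$. By Lemma 3.1, the image under $\mathcal L$ of the test functions in (5.2) is closed. So this element equals $\mathcal LU^1$ for one such test function, which we extend by zero. Consequently
$$U=\beta_2U^0-U^1-U^2,\qquad\text{where }\mathcal LU^2=G',\quad U^2(t_0)=0.$$
After the interval $I$, we thus have $\mathcal LU=0$ and $\|U\|_{\mathbb E^2}\le CN^{1/4}2^{-N/3}\|U_0\|_{\mathbb X}$.

It remains to raise the exponent from $2$ to $n+3$. By the parabolic Sobolev embedding, $(\vartheta-\mathfrak m\eta,\eta)\in\mathbb F^{\tilde r}$ whenever $(\vartheta,\eta)\in\mathbb E^r$ and $1/r-1/\tilde r<1/(n+2)$. Apply (3.5) and Lemma 3.1 finitely many times, with cutoffs that rise from $0$ to $1$ on successive parts of the next interval of length $N^{-1/4}$. This costs a fixed power of $N$, and the estimate follows. $\square$

**Proof of Theorem 2.1.** Isotopy is clearly necessary. For sufficiency, we first show that small deviations at time $T/2$ can be removed exactly.

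Set $N_j=(j+j_0)^5$, $t_0=T/2$ and $t_{j+1}=t_j+2N_j^{-1/4}$. Fix $j_0$ so large that $t_\infty:=\lim t_j\le3T/4$, that $N_{j+1}\le1.01N_j$, and that the estimates below hold. Suppose the deviation $U=(\Theta-\bar\theta,h)$ satisfies
$$e_j:=\|U(t_j)\|_{\mathbb X}\le2^{-8N_j}.$$
Add to the source of $\bar\theta$ the control $f_j$ given by Proposition 5.2. This source is unaffected by $X_h$, which is the identity on $\omega$.

The solution of the linearized problem on $(t_j,T)$ has norm at most $C8^{N_j}e_j\le C2^{-5N_j}$ in $\mathbb E$. By the inverse function theorem, the nonlinear problem has a solution that differs from it by at most $C64^{N_j}e_j^2$. The constants are independent of $j$ by Lemma 3.1. We keep this solution on $[t_j,t_{j+1}]$. Then
$$e_{j+1}\le2^{-N_j/4}e_j+C64^{N_j}e_j^2\le2^{-8.25N_j}+C2^{-10N_j}\le2^{-8N_{j+1}},$$
so the construction continues.

The norms of the pieces are summable and $e_j\to0$. Hence the pieces, followed by $U=0$ on $[t_\infty,T]$, form a solution in $\mathbb E$. Since $\|f_j\|_{C^i}\le C_i2^{-5N_j}$ for every $i$, the source $\sum_jf_j$ is smooth.

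Now use the isotopy to choose a motion $\chi_*$ equal to $\chi^0$ near $0$ and to $\bar\chi$ on $[T/4,T]$. Lemma 4.1 and Proposition 4.2, with $\varrho$ small, give a solution on $[0,T/2]$ for which $e_0\le2^{-8N_0}$. Continue it by the construction above. The resulting data are smooth and admissible on $[0,T]$. By Lemma 3.2, the restriction to $\Omega$ is the required trajectory. $\square$

**Remark 5.3.** Accessibility cannot simply be dropped from Proposition 5.1. Consider a stationary ball of radius $1$ at constant temperature, away from the wall. Let $v$ be a Dirichlet eigenfunction of the ball, with eigenvalue $\kappa$ and angular degree $l\ge2$, extended by zero. If $\sigma(l-1)(l+n-1)=\kappa$, then $p=e^{\kappa t}v$, with $q$ determined by (5.3), solves the adjoint problem and vanishes outside the ball.

## 6. The phase field system

We now prove Theorem 2.3. The reference motion is that of $(\theta,\chi)$. Write $\varphi=\varphi_\varepsilon$, $\lambda=\lambda(\varphi)$, and
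$$w=\sqrt{2W(\varphi)},\qquad\psi=\int_0^\varphi\sqrt{2W},\qquad\Lambda=\int_0^\varphi\lambda(r)\,dr,\qquad G=\Lambda-\ell\psi.$$
Let $\tilde d$ be a smooth monotone truncation of $d$, equal to $d$ for $|d|\le\delta_0$ and locally constant for $|d|\ge2\delta_0$. Define
$$\xi=(1-d^2)\zeta(d)\nabla d,\qquad B=-\zeta(d/2)\,\partial_td\,\nabla d.$$
Then $\tilde d^{\,2}\le C(1-|\xi|^2)$. Since $|\nabla d|=1$, we also have

$$(DB)\xi=0,\qquad\partial_t\xi+(B\cdot\nabla)\xi=-(DB)^T\xi, \tag{6.1}$$

and $\partial_t+B\cdot\nabla$ annihilates both $\chi$ and $\tilde d$.

Put $\mathbf a=\sqrt\varepsilon\nabla\varphi$, $\mathsf b=w/\sqrt\varepsilon$, $e=\frac12(|\mathbf a|^2+\mathsf b^2)$ and $\dot\varphi=\partial_t\varphi+B\cdot\nabla\varphi$. Following [13], we use the functionals
$$E=\int_\Omega(e-\xi\cdot\nabla\psi)=\frac12\int_\Omega\big(|\mathbf a-\mathsf b\xi|^2+\mathsf b^2(1-|\xi|^2)\big),$$
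$$E_1=\int_\Omega(\chi-\psi)\tilde d=\int_\Omega|\chi-\psi||\tilde d|.$$
For well prepared data, $E(0)+E_1(0)\to0$, as one sees by integrating $\xi\cdot\nabla\psi$ by parts.

**First estimate.** Let $K=-\varepsilon\Delta\varphi+\varepsilon^{-1}W'(\varphi)$. Integration by parts gives
$$\int K\,B\cdot\nabla\varphi=\int\big(\mathbf a\cdot(DB)\mathbf a-e\operatorname{div}B\big),$$
$$\int(\operatorname{div}\xi)\,B\cdot\nabla\psi=\int\big((B\cdot\nabla)\xi+\xi\operatorname{div}B-(DB)\xi\big)\cdot\nabla\psi.$$
Using these identities, (6.1) and $\nabla\psi=\mathsf b\,\mathbf a$, we find
$$\frac{dE}{dt}=\int(K+w\operatorname{div}\xi)\dot\varphi-\int(\mathbf a-\mathsf b\xi)\cdot(DB)(\mathbf a-\mathsf b\xi)+\int(e-\xi\cdot\nabla\psi)\operatorname{div}B.$$
The last two terms are bounded by $CE$. Since $\dot\varphi=0$ almost everywhere on $\{\varphi=0\}\cup\{\varphi=1\}$, the constraint drops out of (1.2) after multiplication by $\dot\varphi$. Thus
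$$\begin{aligned}\sigma(K+w\operatorname{div}\xi)\dot\varphi={}&-\varepsilon\dot\varphi^2+\sqrt\varepsilon\,\dot\varphi\big[B\cdot(\mathbf a-\mathsf b\xi)+\mathsf b\,(B\cdot\xi+\sigma\operatorname{div}\xi+\ell\theta)\big]\\&+(\theta_\varepsilon-\theta)\lambda\dot\varphi+\theta\,(\partial_t+B\cdot\nabla)G.\end{aligned}$$
The function $B\cdot\xi+\sigma\operatorname{div}\xi+\ell\theta$ is Lipschitz continuous and vanishes on $S(t)$ by (1.4). So the square bracket has squared $L^2$ norm at most $CE$. Moreover,
$$\frac{dE_1}{dt}=-\int\tilde d\,w\dot\varphi+\int(\chi-\psi)\tilde d\operatorname{div}B.$$
Young's inequality now yields

$$\frac d{dt}(\sigma E+E_1)+\frac\varepsilon2\int\dot\varphi^2\le C(E+E_1)+\int(\theta_\varepsilon-\theta)\lambda\dot\varphi+\int\theta\,(\partial_t+B\cdot\nabla)G. \tag{6.2}$$

**Second estimate.** Set $\mu=\Lambda-\ell\chi$. By (2.1), $|\mu|\le C|\psi-\chi|\le C$. For $x\in S(t)$, let $\bar\mu(t,x)=\int_{-4\delta_0}^{4\delta_0}|\mu(t,x+z\nu)|\,dz$. Because $\mu$ is bounded, $\bar\mu^2\le C\int|\mu||z|\,dz$. Hence

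$$\|\bar\mu(t)\|_{L^2(S(t))}^2\le CE_1(t). \tag{6.3}$$

The temperature difference solves
$$(\partial_t-\Delta)(\theta_\varepsilon-\theta)=-\partial_t\mu=\operatorname{div}(B\mu)-\lambda\dot\varphi-\mu\operatorname{div}B.$$
We split it as $\vartheta_1+\vartheta_2$, where, with the heat kernel $\Phi$ of $\mathbb R^n$,
$$\vartheta_2(t,x)=\int_0^t\!\!\int\nabla\Phi(t-s,x-y)\cdot B(s,y)\,\mu(s,y)\,dy\,ds.$$
The support of $B$ is away from $\Gamma$. So $g_2:=-(\partial_{\mathbf n}+\tau\partial_t+\alpha)\vartheta_2$ satisfies $|g_2(t)|^2\le C\int_0^tE_1$ on $\Gamma$. Testing the equation for $\vartheta_1$ with $\vartheta_1$, we obtain

$$\frac12\frac d{dt}\Big(\int_\Omega\vartheta_1^2+\tau\int_\Gamma\vartheta_1^2\Big)\le-\int\vartheta_1\lambda\dot\varphi+CE_1+C\int_0^tE_1. \tag{6.4}$$

Here we used (6.3) and the bound $|\int\vartheta_1\mu\operatorname{div}B|\le C\|\vartheta_1\|_{H^1}\|\bar\mu\|_{L^2(S(t))}$, which follows from the one-dimensional Sobolev inequality along normals.

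When (6.2) and (6.4) are added, the terms containing $\vartheta_1\lambda\dot\varphi$ cancel. By (2.1), the remaining coupling term satisfies
$$\int\vartheta_2\lambda\dot\varphi\le\frac\varepsilon2\int\dot\varphi^2+C\int\vartheta_2^2\,\mathsf b^2.$$

**Third estimate.** We claim that, for every $t_1\le T$,

$$\int_0^{t_1}\!\!\int_\Omega\vartheta_2^2\,\mathsf b^2\le C\int_0^{t_1}(E+E_1). \tag{6.5}$$

Since $\mu$ is bounded, so is $\vartheta_2$. By the definition of $E$, it suffices to estimate $\iint\vartheta_2^2\,\mathsf b^2|\xi|^2$. We may thus assume that $x$ lies in the tube.

Put $z=d(t,x)$, $z'=d(s,y)$ and $D=|x-y|+|t-s|^{1/2}$. Taylor's formula gives $|(x-y)\cdot\nabla d(s,y)|\le|z|+|z'|+CD^2$. As $B$ is parallel to $\nabla d$,
$$|\nabla\Phi(t-s,x-y)\cdot B(s,y)|\le CD^{-n-2}\min\{D,\ |z|+|z'|+D^2\}.$$
The set $\{D\le|z|\}$ therefore contributes at most $C|z|$ to $\vartheta_2$.

On its complement we have $|z|+|z'|+D'\le CD$, where $D'$ is the parabolic distance between the projections of $(t,x)$ and $(s,y)$ on $\mathcal S$. There the kernel is bounded by
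$$C\big(k_z+k_{z'}+(D')^{-n}\big),\qquad k_z:=|z|\,(|z|+D')^{-n-2}.$$
Parabolic balls of radius $R$ in $\mathcal S$ have measure comparable to $R^{n+1}$. A dyadic decomposition shows that the operators with kernels $k_z$ and $(D')^{-n}$ are dominated, uniformly in $z$, by the parabolic maximal operator $\mathcal M$ of $\mathcal S$. This operator is bounded on $L^2(\mathcal S)$.

Replace $\mu$ by zero after $t_1$. Then
$$|\vartheta_2(t,x)|\le C|d|+C(\mathcal M\bar\mu+\mathcal R)(t,\Pi x),$$
where $\mathcal R$ is the integral of $k_{z'}|\mu|$. For every $v\ge0$ on $\mathcal S$, Fubini's theorem gives $\int_{\mathcal S}\mathcal Rv\le C\int_{\mathcal S}\bar\mu\,\mathcal Mv$. Hence $\|\mathcal R\|_{L^2}\le C\|\bar\mu\|_{L^2}$. Set $\Upsilon=\min\{1,(\mathcal M\bar\mu+\mathcal R)^2\}$, extended as a constant along normals. We have shown that
$$\vartheta_2^2\le C(d^2+\Upsilon),\qquad\int_{\mathcal S}\Upsilon\le C\int_0^{t_1}E_1.$$
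At each time, $\int d^2\mathsf b^2|\xi|^2\le CE$. Moreover, $\mathsf b^2|\xi|^2\le2\xi\cdot\nabla\psi+|\mathbf a-\mathsf b\xi|^2$. Integrating by parts along normals, we get
$$\int\Upsilon\,\mathsf b^2|\xi|^2\le-2\int\Upsilon\,\psi\operatorname{div}\xi+2E\le C\int_{S(t)}\Upsilon+2E.$$
This proves (6.5).

**Conclusion of the proof.** The function $\theta$ is Lipschitz continuous in $(t,x)$. After integration by parts, the time integral of the last term in (6.2) is therefore at most $C\sup_{s\le t}\|G(s)\|_{L^1}$. Now $G$ is a continuous function of $\varphi$ that vanishes at $0$ and $1$, and $\int e\le E+C$. Hence, for every $\delta>0$,
$$\|G\|_{L^1}\le\delta+C_\delta\int W(\varphi)\le\delta+C_\delta\,\varepsilon\,(1+E).$$
Combine this with (6.2), (6.4) and (6.5), and apply the Gronwall lemma. Letting first $\varepsilon$ and then $\delta$ tend to zero, we obtain
$$\sup_{[0,T]}\big(E+E_1+\|\vartheta_1\|_{L^2}^2\big)\to0.$$
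It follows that $\psi-\chi\to0$ in $L^1(\Omega)$, uniformly in time. The map $\varphi\mapsto\psi$ is an increasing homeomorphism of $[0,1]$, so $\varphi-\chi$ and $\mu$ tend to zero in $C([0,T];L^2)$. Finally, $\sup_t\|\vartheta_2\|_{L^2}\le C\sup_t\|\mu\|_{L^2}\to0$. $\square$

**Proof of Corollary 2.4.** Part (i) follows from Theorems 2.1 and 2.3.

For (ii), use the Lebesgue density theorem and the Vitali covering theorem. They give finitely many disjoint closed balls in $\Omega$, each labelled $0$ or $1$, such that outside a set of measure $\delta/2$ every point lies in a ball whose label equals $\mathbf 1_A$ at that point.

Both phases are present initially. So we can choose equally many small disjoint closed balls, each inside the phase given by the corresponding label. Since $\Omega$ is connected and $n\ge2$, a compactly supported isotopy carries the small balls onto the first family: shrink them, move them one at a time along paths avoiding the others, and expand them. The resulting motion ends at a configuration within $\delta/2$ of $\mathbf 1_A$ in $L^1(\Omega)$.

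Theorem 2.2 provides a trajectory with $\int_\Omega|\chi(T)-\mathbf 1_A|^2\le\delta$. Theorem 2.3, applied to its control, completes the proof. $\square$

## 7. Appendix

We record the form of the Carleman estimate of [14] used in Section 5. It involves no condition on the interface or the wall.

**Lemma 7.1.** *Assume that $\omega_0$ meets every region. There is a function $\gamma(t,x)$, smooth up to the boundary in each region and comparable to the distance from $S_*(t)\cup\partial O$, such that*
$$s^{3/2}\|e^{s\gamma}w\|_{L^2}\le C\|e^{s\gamma}(\partial_t+\Delta)w\|_{L^2}+Cs^{3/2}\big\|e^{s\gamma}(|w|+|\nabla w|)\big\|_{L^2((0,T)\times\omega_0)}$$
*for all large $s$ and all smooth $w$ with compact support in $((0,T)\times O)\setminus\mathcal S$.*

*Proof.* By [14, Lemma 1.1], each initial region carries a smooth function that is positive inside, zero on the boundary, and has no critical point in the closed region outside $\omega_0$. Transport these functions by the motion to obtain $\gamma_0(t,x)$, and put $\gamma=e^{K\gamma_0}-1$ with a constant $K$. For $v=e^{s\gamma}w$,
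$$e^{s\gamma}(\partial_t+\Delta)w=A_1v+A_2v+s(\Delta\gamma-\partial_t\gamma)v,$$
where $A_1v=\Delta v+s^2|\nabla\gamma|^2v$ and $A_2v=\partial_tv-2s\nabla\gamma\cdot\nabla v-2s(\Delta\gamma)v$. Integration by parts gives
$$\begin{aligned}(A_1v,A_2v)={}&s\iint\big(2\nabla^2\gamma(\nabla v,\nabla v)+\Delta\gamma\,|\nabla v|^2\big)\\&+s^3\iint\big(2\nabla^2\gamma(\nabla\gamma,\nabla\gamma)-\Delta\gamma\,|\nabla\gamma|^2\big)v^2+O(s^2)\|v\|_{L^2}^2.\end{aligned}$$
Fix $K$ large. Outside $\omega_0$, the two integrands are at least $c|\nabla v|^2$ and $cv^2$, respectively. In $\omega_0$ they are at least $-C|\nabla v|^2$ and $-Cv^2$. Since $\|A_1v+A_2v\|^2\ge2(A_1v,A_2v)$, the assertion follows by absorbing the terms $O(s^2)\|v\|_{L^2}^2$. $\square$
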